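\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,paralist}
\usepackage[margin=2.7cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\newtheorem*{mainthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\sd}{\operatorname{sd}}
\newcommand{\Lk}{\operatorname{Lk}}
\newcommand{\Vol}{\operatorname{Vol}}

\title{Lattice polytopes have at most exponentially many triangulations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In 1999 Orevkov asked how fast the number of lattice triangulations of the cube $[0,n]^d$ grows. Its logarithm lies between constant multiples of $n^d$ and $n^d\log n$, and he showed that the first order is the right one for $d=2$. We prove that the logarithm is asymptotic to $c_d\,n^d$ in every dimension $d\ge2$. More generally, a lattice $d$-polytope of normalized volume $V$ has at most $2^{O_d(V)}$ lattice triangulations, regular or not. The proof shows that the combinatorial type of a triangulation and the volumes of its simplices determine its vertices up to exponentially many choices.
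\end{abstract}

\section{Introduction}

Triangulations with vertices in $\Z^d$ are the input of Viro's combinatorial patchworking, and they describe the crepant toric resolutions of Gorenstein toric singularities. Let $t_d(n)$ be the number of such triangulations of $[0,n]^d$. Independent choices in small subcubes show that $\log t_d(n)$ has order at least $n^d$. A triangulation has at most $d!\,n^d$ simplices of dimension $d$, each taken from a list of polynomial length, so the order is at most $n^d\log n$. Orevkov recorded these two estimates and asked for the truth.

\begin{problem}[Orevkov \cite{Orevkov}]\label{prob}
For fixed $d\ge 2$, determine the asymptotics of $\log t_d(n)$ as $n\to\infty$.
\end{problem}

He removed the factor $\log n$ for $d=2$. Anclin \cite{Anclin} later found a short argument for planar triangulations that use all lattice points; see Kaibel--Ziegler \cite{KZ} for much more on this case. In fact, Ajtai, Chv\'atal, Newborn and Szemer\'edi \cite{ACNS} had shown that the number of triangulations of any planar point set is at most exponential in its size. All these proofs depend on the fact that edges in the plane obstruct each other by crossing.

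For $d\ge3$ we know of two partial results. First, a \emph{regular} triangulation is determined by its Gelfand--Kapranov--Zelevinsky vector \cite{GKZ}. For a lattice polytope this is a vector of nonnegative integers with sum $(d+1)V$, which gives an exponential bound in the regular case; compare \cite{DMR}. Second, Adiprasito and Benedetti proved that convex complexes become collapsible after one barycentric subdivision \cite{AB}. Using local constructions \cite{DJ,BZ}, they deduced that convex triangulations have only exponentially many \emph{combinatorial types} \cite{ABCheeger}. But a combinatorial type does not say which lattice point each vertex occupies. The obvious bound on the number of assignments is factorial, and this brings the logarithm back.

We close the gap by using the method of \cite{AB} twice. That method, which refines one of Chillingworth \cite{Chillingworth}, dismantles a complex starting from its farthest vertex. Its point is to enlarge the statement until the link met at each step is an instance of the same statement in lower dimension. Our first use of it is the original one, and serves to count combinatorial types.

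The second use recovers the coordinates. The volumes of the simplices are positive integers with sum $V$, so they can be written down with $V$ bits. They impose equations of degree $d$ on the coordinates, and B\'ezout's theorem finishes the count \emph{provided that these equations have finitely many complex solutions}. If they do not, some branch of solutions runs off to infinity, and we obtain a configuration over the field of Laurent series. We dismantle it starting from its farthest vertex. By Cramer's rule, the link of that vertex is a configuration of the same kind in a quotient space. Induction then shows that the simplices around the farthest vertices have infinitesimal total volume, although this volume is a positive constant.

\begin{mainthm}
For every $d$ there is a constant $C_d$ for which the following hold.
\begin{compactenum}[\rm(1)]
\item \emph{(Theorem~\ref{thm:lattice})} A lattice $d$-polytope of normalized volume $V$ has at most $C_d^N\binom{V-1}{N-1}$ lattice triangulations with $N$ simplices of dimension $d$, and fewer than $(C_d+1)^V$ in all.
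\item \emph{(Theorem~\ref{thm:cube})} For $d\ge2$, the limit $c_d=\lim_{n\to\infty} n^{-d}\log t_d(n)$ exists, and $0<c_d<\infty$.
\item \emph{(Corollary~\ref{cor:equal})} Every convex $d$-polytope has at most $C_d^N$ triangulations into $N$ simplices of equal volume, even if the vertices may be placed anywhere in the polytope.
\end{compactenum}
\end{mainthm}

Valuations have a long history in problems on volumes. They were applied to dissections by Monsky \cite{Monsky}, Mead \cite{Mead} and Hales--Straus \cite{HS}, and to the bellows conjecture by Connelly--Sabitov--Walz \cite{CSW} and Gaifullin \cite{Gaifullin}. Gaifullin simplifies a complex of short edges in an order dictated by a valuation, and our Lemma~\ref{lem:fill} is a determinantal relative of his argument. Theorems~\ref{thm:AB} and~\ref{thm:types} are variants of results of \cite{AB,ABCheeger,BZ}, proved here in the form we need. The new ingredient is Theorem~\ref{thm:rigid}. We make no attempt to optimize $C_d$.

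\section{Preliminaries}

\subsection{Triangulations and marked types}

Throughout, $P\subset\R^d$ is a convex polytope of dimension $d\ge1$. A \emph{triangulation} of $P$ is a finite geometric simplicial complex with union $P$; its vertices may be arbitrary points of $P$. It is a \emph{lattice triangulation} if all its vertices lie in $\Z^d$. We write $\Vol$ for $d!$ times the Euclidean volume, so that lattice $d$-simplices have positive integer volume. A lattice triangulation is \emph{fine} if every point of $P\cap\Z^d$ is a vertex, and \emph{unimodular} if all its $d$-simplices have volume $1$.

If $T$ triangulates $P$ and $G$ is a face of $P$, the simplices of $T$ in $G$ form a triangulation $T|_G$ of $G$. The \emph{carrier} of a simplex of $T$ is the smallest face of $P$ that contains it.

\begin{definition}
Two triangulations of $P$ have the same \emph{marked type} if some simplicial isomorphism between them preserves the carrier of every vertex.
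\end{definition}

\subsection{Collapsibility of convex complexes}

An \emph{elementary collapse} of a simplicial complex removes a nonempty face that is properly contained in exactly one other face, together with that other face. A complex is \emph{collapsible} if such steps reduce it to a vertex. Cones are collapsible, and if the link of a vertex $v$ in $K$ is collapsible, then $K$ collapses to the deletion $K-v$; see \cite[Section~2]{AB}. For a complex $\mathcal C$ of convex polyhedra, $\sd\mathcal C$ is the simplicial complex of chains of nonempty cells.

The next theorem is due to Adiprasito and Benedetti for subdivisions of polytopes. We allow unbounded cells, which play the role of the hemispheres in their induction.

\begin{theorem}[cf.\ \cite{AB}]\label{thm:AB}
Let $\mathcal C$ be a finite complex of convex polyhedra in $\R^m$, not necessarily bounded, whose union is nonempty and convex. Then $\sd\mathcal C$ is collapsible.
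\end{theorem}

\begin{proof}
We use induction on $m$, the case $m=0$ being trivial. Fix a point $x$ in the union, and let $p(\sigma)$ be the point of the cell $\sigma$ nearest to $x$. Since nearest points are unique,
\begin{equation}\label{eq:near}
\rho\subset\sigma\ \Longrightarrow\ |p(\sigma)-x|\le|p(\rho)-x|,\quad\text{with equality only if }p(\sigma)=p(\rho).
\end{equation}
Group the cells according to the point $p=p(\sigma)$. The group of $p$ contains the cell $\tau$ that has $p$ in its relative interior, and all its members contain $\tau$. List the groups by increasing $|p-x|$, breaking ties arbitrarily, and list $\tau$ first within its group. It suffices to show that for each cell but the first, the chains of earlier cells comparable to it form a collapsible complex. There are two cases.

Let $\sigma\ne\tau$ belong to the group of $p$. By \eqref{eq:near}, an earlier face of $\sigma$ lies in the same group. Hence all earlier cells comparable to $\sigma$ contain $\tau$, and the complex in question is a cone with apex $\tau$.

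Now consider $\tau$ itself, with $p\ne x$. By \eqref{eq:near}, the earlier cells comparable to $\tau$ are the cells $\sigma\supsetneq\tau$ that contain a point closer to $x$ than $p$. Let $E$ be the linear space orthogonal to $\tau$; it contains $x-p$. For $\sigma\supset\tau$, let $K_\sigma$ be the intersection of $E$ with the tangent cone of $\sigma$ at $p$. These cones form a fan with convex union, and this union contains $x-p$. A cell $\sigma\supset\tau$ has a point closer to $x$ than $p$ exactly when $K_\sigma$ meets
\[H=\{y\in E:\langle y,x-p\rangle=1\}.\]
A cone that meets $H$ does so in its relative interior. So the poset of these cells is isomorphic to the poset of nonempty slices $K_\sigma\cap H$. The slices form a polyhedral complex with nonempty convex union in an affine space of dimension less than $m$, and induction applies.
\end{proof}

\subsection{Chains and determinants}

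Let $I$ be a finite set. A \emph{$j$-chain on $I$} is an integer combination of oriented $(j+1)$-subsets of $I$, with the usual augmented boundary operator $\partial$. Its \emph{simplices} are the subsets with nonzero coefficient. Every cycle on $I$ of dimension $j\geq 0$ is a boundary.

If $\omega$ is an alternating $r$-form on an $r$-dimensional vector space, Cramer's rule reads
\begin{equation}\label{eq:cramer}
\omega(a_1,\dots,a_r)\,w=\sum_{i=1}^r(-1)^{i-1}\,\omega(w,a_1,\dots,a_{i-1},a_{i+1},\dots,a_r)\,a_i .
\end{equation}
Given a field $F$ and a map $x\colon I\to F^d$, put $\hat x_v=(x_v,1)\in F^{d+1}$ and
\[\det\nolimits_x[v_0,\dots,v_d]=\det(\hat x_{v_0},\dots,\hat x_{v_d}),\]
and extend this linearly to $d$-chains. The last coordinate of \eqref{eq:cramer} says that $\det_x$ vanishes on boundaries. Consequently,
\begin{equation}\label{eq:stokes}
\partial Y=\partial Z\quad\Longrightarrow\quad\det\nolimits_x Y=\det\nolimits_x Z .
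\end{equation}

\section{Enumeration of marked types}

We describe a triangulation one face of $P$ at a time. Within a face, a collapse tells us how to glue the simplices together. This is the local construction technique of \cite{DJ,BZ}, arranged so that the boundary is given in advance.

\begin{lemma}\label{lem:word}
Let $S$ be a triangulation of a polytope of dimension $k\ge2$, with $M$ simplices of dimension $k$. Suppose the abstract boundary complex $\partial S$ is given, with an order on its vertices. Then the abstract complex $S\supset\partial S$ can be reconstructed from a word of length at most $2(k+1)(k+1)!\,M$ in an alphabet of $k+4$ letters. The reconstruction detects where the word ends, and orders the new vertices.
\end{lemma}

\begin{proof}
\emph{The flag graph.} Call the maximal chains $\sigma_0\subset\dots\subset\sigma_k$ of $S$ \emph{inner flags}, and the maximal chains $\sigma_0\subset\dots\subset\sigma_{k-1}$ of $\partial S$ \emph{outer flags}. There are at most $2(k+1)!\,M$ flags in all. They are the nodes of a graph $\Gamma$. Two inner flags, or two outer flags, are joined by an edge of color $i$ if they differ exactly in $\sigma_i$. Each outer flag is also joined, by an edge of color $k$, to the unique inner flag that extends it. Every node then has exactly one edge of each color $0,\dots,k$.

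The graph determines $S$. The $k$-simplices correspond to the components formed by the inner flags and the colors $0,\dots,k-1$. The vertices correspond to the components formed by all flags and the colors $1,\dots,k$, because any two $k$-simplices at a vertex $v$ are connected through $(k-1)$-simplices containing $v$. A vertex lies in a $k$-simplex when the two components meet.

Call an edge of $\Gamma$ \emph{old} if both its ends are outer flags. The inner flags are the $k$-faces of $\sd S$. The edges that are not old are in bijection with the $(k-1)$-faces of $\sd S$: an edge of color $i$ corresponds to the chain that omits dimension $i$ from an inner flag at its end.

\smallskip\noindent
\emph{The collapse.} By Theorem~\ref{thm:AB}, we can fix a collapse of $\sd S$ to a vertex. Each inner flag $f$ is removed together with an edge at $f$. The other end of that edge is an outer flag or an inner flag removed earlier; call it the \emph{parent} of $f$. These edges form a spanning forest rooted at the outer flags.

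Every other edge $r$ that is not old is removed together with a $(k-2)$-face $\eta$ of $\sd S$. We call $r$ a \emph{closing edge}. If $r$ has color $i$, then $\eta$ omits dimension $i$ and one more dimension $j$, which we call the \emph{hinge} of $r$. Consider the cycle of colors $i,j$ through $r$. Each of its edges is old or corresponds to a face containing $\eta$. This has two consequences.
\begin{compactenum}[(a)]
\item Every other closing edge on this cycle is removed before $r$, since $\eta$ is free when $r$ is removed.
\item No other closing edge on this cycle has color $i$ and hinge $j$, since it too would be removed together with $\eta$.
\end{compactenum}

\smallskip\noindent
\emph{The word.} For each node and each color, record one letter. It says that the corresponding edge is old, or leads to the parent, or leads to a child, or is a closing edge with hinge $j\in\{0,\dots,k\}$. List the outer flags first, in the order induced by the vertex order, and then the remaining nodes in breadth-first order along the forest. Reading this word, we create a new node for each letter ``child''. So we recover the forest, and we know when the word ends. The old edges are known from $\partial S$.

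It remains to recover the closing edges. Suppose that the edge of color $i$ at a node $f$ is still unknown and has hinge $j$. Walk from $f$ along known edges of colors $j,i,j,\dots$ as far as possible. If the walk stops at a node $f'$ because its edge of color $i$ is unknown, and if that edge has hinge $j$, join $f$ to $f'$. By (b), this rule only produces correct edges. By (a), it applies to the unknown closing edge that comes first in the collapse. Hence it eventually produces all of $\Gamma$. We order the new vertices of $S$ by their first appearance in the list of nodes.
\end{proof}

\begin{theorem}\label{thm:types}
There is a constant $A_d$ such that the triangulations of any $d$-polytope $P$ with $N$ simplices of dimension $d$ have at most $A_d^N$ marked types.
\end{theorem}

\begin{proof}
Fix an order of the faces of $P$ by increasing dimension, and let $T$ be such a triangulation. For a face $G$, let $M_G$ be the number of simplices of $T|_G$ of dimension $\dim G$. We describe the complexes $T|_G$ in turn. For an edge $G$ we write $M_G$ in unary. For $\dim G\ge2$ the boundary of $T|_G$ has already been described, and we use Lemma~\ref{lem:word}. The vertices created at this step are those with carrier $G$, so the concatenated word determines the marked type of $T$.

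A simplex counted by $M_G$ has carrier $G$. Hence $\sum_G M_G\le 2^{d+1}N$, and the word has length at most $2^{d+2}(d+1)(d+1)!\,N$ in an alphabet of $d+4$ letters. Since its end can be detected, we may pad it to exactly this length.
\end{proof}

\section{Rigidity of triangulations with prescribed volumes}

Let $F=\C((t))$ be the field of Laurent series, with the absolute value $|f|=2^{-\operatorname{ord}f}$. Thus $|f+g|\le\max(|f|,|g|)$, and nonzero constants have absolute value $1$. On a vector space over $F$ with a chosen basis, let $\|\cdot\|$ be the maximum of the absolute values of the coordinates. For $w\neq0$, formula \eqref{eq:cramer} gives
\begin{equation}\label{eq:ineq}
|\omega(a_1,\dots,a_r)|\le\max_i\ |\omega(w,a_1,\dots,a_{i-1},a_{i+1},\dots,a_r)|\cdot\frac{\|a_i\|}{\|w\|}.
\end{equation}
The following class of complexes is designed to be closed under taking the link of a farthest vertex.

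\begin{definition}
Let $W$ be an $F$-vector space of dimension $r\ge1$, let $\omega$ be an alternating $r$-form on it, and let $(w_v)_{v\in I}$ be a finite family in $W$. The \emph{complex of small sets} consists of all $A\subset I$ such that $|\omega(w_{v_1},\dots,w_{v_r})|\le1$ for all $v_1,\dots,v_r\in A$.
\end{definition}

\begin{lemma}\label{lem:fill}
The complex $K$ of small sets satisfies $\widetilde H_j(K;\Z)=0$ for all $j\ge r-1$.
\end{lemma}

\begin{proof}
We use induction on $r$ and then on $|I|$. If $r=1$, or if all $w_v$ are zero, then $K$ is a simplex or $\{\emptyset\}$, and the claim holds. Otherwise choose a basis of $W$, and choose $u\in I$ with $\|w_u\|$ maximal. Let $K'$ be the complex of small sets for the images of the vectors $w_v$, $v\ne u$, in $W/Fw_u$, with respect to the form $\omega(w_u,\cdot)$.

We claim that $\Lk(u,K)=K'$. The inclusion $\subset$ is clear. Conversely, let $A\in K'$. The $r$-subsets of $A\cup\{u\}$ that contain $u$ satisfy the required bound by definition. Those that do not contain $u$ satisfy it by \eqref{eq:ineq} with $w=w_u$, because $w_u$ is longest. This proves the claim.

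The Mayer--Vietoris sequence for the deletion and the star of $u$ contains
\[\widetilde H_j(K-u)\longrightarrow\widetilde H_j(K)\longrightarrow\widetilde H_{j-1}(K').\]
For $j\ge r-1$, both outer groups vanish by induction.
\end{proof}

\begin{lemma}\label{lem:top}
Let $x\colon I\to F^d$ be a map, and let $U$ be the set of those $v\in I$ for which $\|\hat x_v\|$ is maximal. Let $Z$ be a $d$-chain on $I$. Suppose that every simplex $\sigma$ of $Z$ meets $U$ and satisfies $|\det_x\sigma|\le1$, and that no simplex of $\partial Z$ meets $U$. Then $|\det_x Z|<1$.
\end{lemma}

\begin{proof}
Call a $d$-chain $Y$ \emph{admissible} if $\partial Y=\partial Z$ and all its simplices $\sigma$ satisfy $|\det_x\sigma|\le1$, with strict inequality when $\sigma$ misses $U$. The chain $Z$ is admissible. We remove the vertices in $U$ one at a time.

Let $Y$ be admissible, and let $u\in U$ occur in $Y$. Write $Y=u*\lambda+Y'$, where $*$ is the join and $u$ occurs in neither $\lambda$ nor $Y'$. Then
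\[\partial Y=\lambda-u*\partial\lambda+\partial Y'.\]
As $u$ does not occur in $\partial Y$, we have $\partial\lambda=0$.

Consider the images in $F^{d+1}/F\hat x_u$ of the vectors $\hat x_v$ with $v$ occurring in $\lambda$, together with the $d$-form $\det(\hat x_u,\cdot)$. Since $Y$ is admissible, $\lambda$ is a $(d-1)$-cycle in their complex of small sets. By Lemma~\ref{lem:fill}, it is the boundary of a $d$-chain $\mu$ in that complex. For each simplex $\sigma$ of $\mu$, inequality \eqref{eq:ineq} in $F^{d+1}$ gives
\[|\det\nolimits_x\sigma|\le\max_{v\in\sigma}\frac{\|\hat x_v\|}{\|\hat x_u\|}.\]
The right side is at most $1$, and it is less than $1$ if $\sigma$ misses $U$. Also $\partial(\mu+Y')=\partial Y$. So $\mu+Y'$ is admissible. It does not use $u$, and it uses no vertex that $Y$ did not use.

After at most $|U|$ steps we reach an admissible chain $Y$ all of whose simplices miss $U$. Then $|\det_xY|<1$, and $\det_xZ=\det_xY$ by \eqref{eq:stokes}.
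\end{proof}

Now fix a triangulation $T$ of $P$, with vertex set $I$. Orient its $d$-simplices so that their determinants are positive, and let $c$ be their sum. A \emph{placement} of $T$ over a field containing $\R$ is a map $x$ that sends each $v\in I$ into the affine span, over that field, of the carrier of $v$. Thus the vertices of $P$ stay fixed, while the other boundary vertices may slide. The next lemma lets us ignore the sliding.

\begin{lemma}\label{lem:collar}
There is a $d$-chain $b$ on $I$ such that each simplex of $b$ has all its vertices in one proper face of $P$, and only vertices of $P$ occur in $\partial(c+b)$. For every placement $x$, all simplices of $b$ have determinant zero, and $\det_xc=\Vol P$.
\end{lemma}

\begin{proof}
For $v\in I$, choose a vertex $\varphi(v)$ of the carrier of $v$. The map $\varphi$ induces a chain map. To a simplex $\tau$ of $\partial T$ assign the full simplex on the vertices of $T$ that lie in the carrier of $\tau$. This is an acyclic carrier for both $\varphi$ and the identity. So there is a chain homotopy $h$, carried by it, with $\partial h+h\partial=\varphi-\mathrm{id}$. Put $b=h(\partial c)$. Then
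\[\partial(c+b)=\varphi(\partial c)=\partial\varphi(c).\]
A placement sends the vertices of any simplex of $b$ into a hyperplane, so its determinant is zero. By \eqref{eq:stokes}, $\det_xc=\det_x\varphi(c)$, which does not depend on the placement. For the original placement it equals $\Vol P$.
\end{proof}

\begin{theorem}\label{thm:rigid}
Let $T$ be a triangulation of $P$ with $n$ vertices, and assign a positive real number $a_\sigma$ to each of its $d$-simplices. Then at most $d^{\,dn}$ placements $x$ over $\C$ satisfy $\det_x\sigma=a_\sigma$ for all $\sigma$.
\end{theorem}

\begin{proof}
These placements form an algebraic subset $X$ of a complex affine space of dimension $D\le dn$, and $X$ is defined by equations of degree at most $d$. We first show that $X$ is finite.

Otherwise $X$ contains an irreducible curve. Some coordinate is nonconstant on this curve, and so has a pole at a point of its smooth projective model. Expanding all coordinates in a local parameter at that point, we obtain a placement $x$ over $F$ with
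\[\det\nolimits_x\sigma=a_\sigma\ \text{ for all }\sigma,\qquad\max_v\|\hat x_v\|>1.\]
Let $U$ be the set of vertices where the maximum is attained. It contains no vertex of $P$.

Take $b$ from Lemma~\ref{lem:collar}, and let $Z$ be the part of $c+b$ formed by the simplices that meet $U$. A $(d-1)$-simplex meeting $U$ has the same coefficient in $\partial Z$ as in $\partial(c+b)$, namely zero. Each simplex of $Z$ has a constant determinant, hence one of absolute value at most $1$. Lemma~\ref{lem:top} therefore gives $|\det_xZ|<1$. However,
\[\det\nolimits_xZ=\sum_{\sigma\cap U\neq\emptyset}a_\sigma\]
is a nonempty sum of positive real numbers. It is a nonzero constant, so $|\det_xZ|=1$. This contradiction shows that $X$ is finite.

Since $X$ is finite, a generic linear combination of its equations does not vanish identically on any given irreducible variety of positive dimension. Hence $D$ generic linear combinations still have only finitely many common zeros. By B\'ezout's theorem they have at most $d^D$.
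\end{proof}

\begin{cor}\label{cor:rigid}
Let $T$ be a triangulation of $P$ with $N$ simplices of dimension $d$, and assign a positive number $a_\sigma$ to each of them. At most $d^{\,d(d+1)N}$ triangulations of $P$ admit a carrier-preserving isomorphism from $T$ that takes each $\sigma$ to a simplex of volume $a_\sigma$.
\end{cor}

\begin{proof}
Such an isomorphism is a real placement $x$ with $\det_x\sigma=\pm a_\sigma$, and it determines the triangulation. In both triangulations, adjacent $d$-simplices lie on opposite sides of their common face. So all the signs agree, and they are positive because $\det_xc=\Vol P$. Now apply Theorem~\ref{thm:rigid}, noting that $T$ has at most $(d+1)N$ vertices.
\end{proof}

\subsection*{Lattice triangulations and Orevkov's problem}

Put $C_d=A_d\cdot d^{\,d(d+1)}$. Theorem~\ref{thm:types} and Corollary~\ref{cor:rigid} immediately give the following.

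\begin{cor}\label{cor:equal}
A convex $d$-polytope has at most $C_d^N$ triangulations into $N$ simplices of equal volume.
\end{cor}

\begin{theorem}\label{thm:lattice}
Let $P$ be a lattice $d$-polytope with $\Vol P=V$. Then $P$ has at most $C_d^N\binom{V-1}{N-1}$ lattice triangulations with $N$ simplices of dimension $d$. In particular, it has fewer than $(C_d+1)^V$ lattice triangulations.
\end{theorem}

\begin{proof}
Choose a representative $T$ for each of the at most $A_d^N$ marked types. A lattice triangulation of that type assigns to the $d$-simplices of $T$ positive integer volumes with sum $V$. There are $\binom{V-1}{N-1}$ such assignments, and Corollary~\ref{cor:rigid} bounds the number of triangulations for each. Summing over $N$ gives $C_d(C_d+1)^{V-1}$.
\end{proof}

We can now answer Problem~\ref{prob}.

\begin{theorem}\label{thm:cube}
Let $d\ge2$. The limit of $n^{-d}\log t_d(n)$ exists and is positive and finite. The same holds if only fine triangulations are counted. The number of unimodular triangulations of $[0,n]^d$ is $2^{\Theta(n^d)}$.
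\end{theorem}

\begin{proof}
All upper bounds follow from Theorem~\ref{thm:lattice} with $V=d!\,n^d$.

For the lower bounds, order the lattice points, and give each unit cube its pulling triangulation with respect to this order \cite{DRS}. These triangulations fit together. The result is unimodular, and hence fine, because each vertex of a unit cube has lattice distance at most $1$ from each facet. In each unit square it uses the diagonal through the first vertex. There are $\lfloor (n+1)/2\rfloor^2(n+1)^{d-2}$ pairwise disjoint unit squares, and their diagonals can be chosen independently.

It remains to show that the limits exist. Let $m\ge2$, $n\ge m+2$ and $q=\lfloor n/(m+2)\rfloor$. Divide $[0,n]$ into lattice intervals of length at least $2$, among which are $q$ pairwise disjoint intervals of length $m$. The product subdivision of $[0,n]^d$ contains $q^d$ pairwise disjoint cubes of side $m$. Give each of them an arbitrary lattice triangulation. Every remaining face of the product subdivision has a lattice point in its relative interior. Treat these faces in order of increasing dimension, coning the triangulated boundary of each from such a point. This shows that $t_d(n)\ge t_d(m)^{q^d}$, and hence
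\[\liminf_{n\to\infty}\frac{\log t_d(n)}{n^d}\ \ge\ \frac{\log t_d(m)}{(m+2)^d}.\]
Taking the upper limit in $m$ shows that the limit exists.

If the small cubes carry fine triangulations, insert the unused lattice points by stellar subdivisions. These points lie outside the small cubes, whose triangulations are therefore unchanged. So the same inequality holds for fine triangulations.
\end{proof}

\begin{cor}
A lattice $d$-polytope of normalized volume $V$ has at most $2^{O_d(V)}$ subdivisions into lattice polytopes. Combinatorial patchworking produces at most $2^{O_d(m^d)}$ hypersurfaces of degree $m$ in $\R\mathrm P^d$, even when non-regular triangulations are allowed as in \cite{IS}.
\end{cor}

\begin{proof}
Pulling the vertices refines a lattice subdivision to a lattice triangulation. The subdivision is recovered by saying which of the at most $(d+1)V$ simplices of dimension $d-1$ lie in its $(d-1)$-skeleton. A patchwork is specified by a lattice triangulation of a simplex of normalized volume $m^d$, together with a sign at each of its at most $(d+1)m^d$ vertices.
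\end{proof}

\end{document}
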